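\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Arnold diffusion in arbitrary dimension]
{Arnold diffusion along normally hyperbolic manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a symplectic map with a normally hyperbolic horseshoe, that is, a Smale horseshoe whose points are replaced by copies of a closed symplectic manifold. This is the a priori chaotic setting for Arnold diffusion. The center manifold may have any dimension, and its dynamics need only be slow compared with the normal rates. We assume no twist, convexity or integrability, and there is no small parameter. One condition is imposed on the normal rates; it is automatic in codimension two and near products with a center of subexponential growth.

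We prove that an open and dense set of such maps is mixing on the whole horseshoe. In particular, there are orbits that accumulate on every point of the center manifold. Density holds in both the smooth and the analytic category.

As an application, we couple a geodesic flow having a transverse homoclinic orbit to an arbitrary Hamiltonian system on a closed manifold. For a generic potential, at every large energy, some orbits are dense in the phase space of the second system. If the geodesic flow is Anosov, the coupled flow is ergodic on each of these energy levels.

The mechanism uses small loops of homoclinic excursions. Such a loop moves the center variables along the Hamiltonian vector field of its own symplectic area.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The instability problem with many slow variables}
Arnold \cite{Arnold} gave an example in which a small perturbation changes an action variable by an amount of order one, and he conjectured that this behavior is typical. The geometric approach to his problem follows homoclinic excursions to a normally hyperbolic invariant manifold $\Lambda$. Each excursion displaces a point of $\Lambda$ by a scattering map \cite{DLS08}, and one tries to make these displacements add up.

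A model case is Mather's acceleration theorem for geodesic flows with a time-dependent potential \cite{BT,DLS00}. Gidea and de la Llave \cite{GL} showed that, in this model, very little needs to be known about the dynamics in $\Lambda$, provided that one can choose between two homoclinic orbits. Their argument compares the first order terms of two scattering maps in a small parameter.

Without a small parameter, the question is whether a generic system can have a barrier in $\Lambda$ that is preserved by the inner map and by all the scattering maps. When $\Lambda$ is a two-dimensional cylinder carrying a twist map, a barrier is an invariant curve. Moeckel \cite{Moeckel}, Le Calvez \cite{LeCalvez}, and Gelfreich and Turaev \cite{GT} showed that these curves are generically destroyed. Their arguments rest on the topology of the plane. In higher dimension a barrier can be a very irregular set, and Birkhoff's theory of invariant curves has no known substitute. To our knowledge, the question has remained open there.

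We answer it, under the rate conditions of Section \ref{sec:main}, in a strong form: generically there are no barriers, not even measurable ones. The idea is to compare an orbit that makes two excursions, separated by a long stay near $\Lambda$, with the two excursions made separately. The discrepancy is a symplectic map of $\Lambda$ close to the identity. To leading order it is generated by the symplectic area of a small quadrilateral with stable and unstable sides. This area depends on the positions of the homoclinic channels along the stable fibers, and these positions can be perturbed freely. We obtain displacements in every direction, at every point and at every small scale. An invariant set must then be so regular that it is trivial.

\subsection{The a priori chaotic model}
The simplest example is a weak coupling of two systems. The first has a transverse homoclinic orbit. The second lives on a closed symplectic manifold $N$ of any dimension, and may be integrable, or even at rest. The coupled system has an invariant Cantor set of copies of $N$. We show that, for an open and dense set of couplings, typical orbits in this set are dense in it and equidistributed. The KAM tori of the second system, which may fill most of $N$, are no obstacle.

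We also return to geodesic flows. In \cite{GL} the external system is prescribed and does not feel the particle. Here it is Hamiltonian and the interaction is mutual, which is what drives our mechanism. The potential need not be small.

\subsection{Contents of the paper}
Section \ref{sec:main} contains the assumptions, the results and some examples. Section \ref{sec:geom} introduces the holonomies and the functions that record the positions of the channels. Section \ref{sec:blocks} computes the effect of one loop and constructs loops acting in all directions. Section \ref{sec:orbits} deduces mixing. Section \ref{sec:generic} proves genericity and treats geodesic flows.

\subsection{Other related works}
The closest results are those of Gelfreich and Turaev \cite{GT} and of Nassiri and Pujals \cite{NP}. The first paper proves generic drift along a two-dimensional cylinder, for analytic maps, under weaker rate conditions than ours. The second uses symplectic blenders to approximate the product of a horseshoe and an integrable map by robustly transitive examples, in any dimension. It produces an open set of perturbations, but not a dense one. Generic transitivity for pairs of area-preserving surface maps is proved in \cite{KN}.

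With several slow variables, drift has been obtained by perturbative methods in \cite{BG,Treschev,GLS}, and by variational methods, for convex systems, in \cite{CY,BKZ}. Stochastic behavior for measures carried by a normally hyperbolic lamination is studied in \cite{GKMR}.

Several of our tools come from hyperbolic dynamics. Loops of stable and unstable leaves go back to Brin \cite{Brin}. Their relation with symplectic area is familiar for contact Anosov flows \cite{Liverani}. Field, Melbourne and T\"or\"ok \cite{FMT} used asymptotics along homoclinic orbits to prove stable mixing of Axiom A flows. For classes of volume-preserving partially hyperbolic diffeomorphisms, prevalence of stable ergodicity in any center dimension is due to Leguil and Zhang \cite{LZ}. They use continuous families of loops, which do not exist over a Cantor set.

\section{Set-up and main results}\label{sec:main}

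\subsection{Normally hyperbolic horseshoes}
Let $(P,\Omega)$ be a symplectic manifold and let $F$ be a $C^\infty$ symplectic diffeomorphism. Maps need only be defined near the compact sets under discussion. Let $\tau:\Sigma\to\Sigma$ be a topologically mixing two-sided subshift of finite type, given by a transition matrix. We suppose that $\Sigma$ has more than one point and that $\tau$ has a fixed point $o$.

\smallskip
\textsl{A1. There is a compact set $\K\subset P$ that is the disjoint union of closed connected submanifolds $\Lambda_w$, $w\in\Sigma$, of dimension $2d\ge2$. They depend continuously on $w$ in the $C^1$ topology, and $F(\Lambda_w)=\Lambda_{\tau w}$. Over $\K$ there is a continuous invariant splitting $TP=E^s\oplus T\Lambda_w\oplus E^u$ such that, for some metric and some $\theta<1$,}
\[
\|DF|_{E^s}\|<\theta,\qquad \|DF^{-1}|_{E^u}\|<\theta,\qquad
\|DF^{\pm1}|_{T\Lambda_w}\|<\theta^{-1/20}.
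\]

We call the $\Lambda_w$ the leaves. They are automatically symplectic (Subsection \ref{sub:hol}). We write $\Lambda=\Lambda_o$, and we call $f=F|_\Lambda$ the inner map. If $w\ne o$ is homoclinic to $o$, then $\Lambda_w$ is a homoclinic channel: it lies in $W^s(\Lambda)\cap W^u(\Lambda)$, and meets each stable fiber and each unstable fiber exactly once. Conversely, a transverse channel with this property generates a horseshoe of leaves by the Birkhoff--Smale construction; see \cite{Shilnikov} for tori and \cite{GT} for cylinders.

Let $m_w$ be the normalized symplectic volume of $\Lambda_w$. For a Markov measure $\nu$ on $\Sigma$ with full support, put
\[
m_\nu=\int_\Sigma m_w\,d\nu(w).
\]
This is an $F$-invariant probability measure whose support is $\K$.

\subsection{Assumption on the normal rates}
We ask that the weakest stable directions along $\Lambda$ form a narrow band, separated from the others.

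\smallskip
\textsl{A2. Over $\Lambda$ there are a metric, a constant $\mu>1$, a $C^1$ function $\lambda:\Lambda\to(0,\mu^{-20})$, and a continuous invariant splitting $E^s=E^s_1\oplus E^s_2$ with $E^s_1\neq0$, such that $\|Df^{\pm1}\|<\mu$ and, for unit vectors $v$ at $x$,}
\[
\mu^{-1}\lambda(x)<|DFv|<\lambda(x)\quad(v\in E^s_1),\qquad
|DFv|<\mu^{-10}\lambda(x)\quad(v\in E^s_2).
\]

The bundle $E^s_2$ may be zero. If the leaves have codimension two, then A2 follows from A1. We let $E^u=E^u_1\oplus E^u_2$ be the splitting dual to that of $E^s$ with respect to $\Omega$.

\subsection{Assumption on the homoclinic channels}
Identify the local stable fiber of each $x\in\Lambda$ with a neighborhood of $0$ in $E^s_x$, by a map tangent to the identity. Let $s_1$ be the $E^s_1$-component of the resulting coordinate. For $z$ in the stable fiber of $x$, set
\begin{equation}\label{eq:sigma}
\sigma^s(z)=\lim_{j\to\infty}DF^{-j}\,s_1(F^jz)\in E^s_{1,x}.
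\end{equation}
The limit exists and does not depend on the identification (Lemma \ref{lem:sigma}). Reversing time gives a map $\sigma^u$ with values in $E^u_1$.

For a channel $\Lambda_w$, let $a_w(x)$ be the value of $\sigma^s$ at the point where $\Lambda_w$ meets the stable fiber of $x$. Define $b_w(x)$ likewise, using $\sigma^u$ and the unstable fiber. These are sections of $E^s_1$ and $E^u_1$, which we call the positions of the channel. Fix a connection $\nabla$ on $E^s_1$.

\smallskip
\textsl{A3. There are $w_1,\dots,w_n$ homoclinic to $o$ such that, for every $x\in\Lambda$:}
\begin{itemize}
\item[(i)] \textsl{for each nonzero $\xi\in T_x\Lambda$, the vectors $(a_{w_i}(x),\nabla_\xi a_{w_i})$, $1\le i\le n$, span $E^s_{1,x}\oplus E^s_{1,x}$;}
\item[(ii)] \textsl{some $b_{w_i}(x)$ is nonzero.}
\end{itemize}

The choice of connection is immaterial. In codimension two, A3 says only that
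\[
x\longmapsto[a_{w_1}(x):\dots:a_{w_n}(x)]
\]
is an immersion of $\Lambda$ into projective space.

\subsection{Statement of the results}

\begin{thm}\label{thm:mixing}
If $F$ satisfies A1, A2 and A3, then every measure $m_\nu$ is mixing. In particular $F|_\K$ is topologically mixing, and $m_\nu$-almost every orbit is equidistributed and accumulates on every point of $\K$.
\end{thm}

Thus, given any sequence of open sets that meet $\Lambda$, there are orbits that visit them in the prescribed order.

We denote by $\Phi_H$ the time-one map of the Hamiltonian $H$.

\begin{thm}\label{thm:generic}
The symplectic maps satisfying A1, A2 and A3 form an open set in the $C^\infty$ topology, and this set is dense among those satisfying A1 and A2.

More precisely, let $F$ satisfy A1 and A2. Let $\mathcal H$ be any vector space of smooth functions that is $C^\infty$-dense on a compact neighborhood of $\K$. Then $\mathcal H$ has a finite-dimensional subspace $\mathcal W$ such that $\Phi_H\circ F$ satisfies A3 for Lebesgue almost every small $H\in\mathcal W$.
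\end{thm}

If $P$ and $F$ are analytic, $\mathcal H$ may consist of analytic functions, for example polynomials in a closed analytic embedding of $P$. The perturbation is then small on a fixed complex neighborhood.

Next let $(M,g)$ be a closed connected Riemannian manifold. Let $(N,\omega)$ be a closed connected symplectic manifold of positive dimension, and let $K\in C^\infty(N)$ be arbitrary. On $T^*M\times N$ consider
\begin{equation}\label{eq:coupled}
H(q,p,z)=\tfrac12|p|_g^2+K(z)+V(q,z).
\end{equation}

\begin{thm}\label{thm:geodesic}
Suppose that the geodesic flow of $g$ has a hyperbolic periodic orbit with a transverse homoclinic orbit. For each $V$ in a residual subset of $C^\infty(M\times N)$ there is $E_*$ such that, for every $E\ge E_*$:
\begin{itemize}
\item[(a)] the system \eqref{eq:coupled} has orbits of energy $E$ whose projections are dense in $N$;
\item[(b)] if the geodesic flow is Anosov, then the flow of \eqref{eq:coupled} on $\{H=E\}$ is ergodic with respect to the Liouville measure.
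\end{itemize}
\end{thm}

The hypothesis on $g$ is the one made in \cite{GL}.

\subsection{Examples of applications}

\subsubsection{Weak coupling with a chaotic system}\label{sub:product}
Let $F_0$ be a symplectic map with a hyperbolic fixed point that has a transverse homoclinic orbit. Let $f$ be a symplectic diffeomorphism of $N$ whose derivatives grow subexponentially, that is, $j^{-1}\log\|Df^j\|\to0$.

The product $F_0\times f$ satisfies A1, with $\K$ the product of a horseshoe and $N$. It also satisfies A2. Indeed, let $\lambda_0$ be the largest modulus of a stable eigenvalue of the fixed point, and let $E^s_1$ be the sum of the generalized eigenspaces of that modulus. Take $\mu$ close to $1$, $\lambda=\lambda_0\mu^{1/2}$, and adapted metrics.

The leaves of nearby maps are graphs over $N$. Hence an open and dense set of symplectic maps near $F_0\times f$ has orbits whose projections are dense in $N$. The product itself has constant positions $a_w$, and fails A3.

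\subsubsection{Drift of the actions}
Let $f(\phi,I)=(\phi+\nabla h(I),I)$ on $\mathbb T^d\times\mathbb R^d$, with $h$ any smooth function. Fix $0<R_1<R_2$. Consider the maps $\Phi\circ(F_0\times f)$, where $\Phi$ is generated by a small time-dependent Hamiltonian. Those having an orbit from $\{|I|<R_1\}$ to $\{|I|>R_2\}$ form an open and dense set.

Openness is clear. For density, keep $h$ and the Hamiltonian on $\{|I|\le R_2+1\}$, and extend them periodically in $I$. We are then in the previous example, with $N$ a torus. After an arbitrarily small Hamiltonian perturbation there is an orbit dense in $N$. A segment of it goes from $\{|I|<R_1\}$ to $\{|I|>R_2\}$ and stays in the region where the extension changed nothing.

\section{Geometric method}\label{sec:geom}

In Sections \ref{sec:geom}--\ref{sec:orbits} we assume A1 and A2. The letters $C$ and $c$ denote positive constants that depend only on $F$, on the chosen channels and on the chosen charts.

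\subsection{Normal hyperbolicity}\label{sub:nh}
We use the following standard consequences of the rate conditions; see \cite{HPS}, and \cite{Berger} for laminations.

The leaves and the manifolds $W^{s}_\loc(\Lambda_w)$, $W^{u}_\loc(\Lambda_w)$ are of class $C^{20}$, and vary continuously with $w$ in that topology. The manifold $W^s_\loc(\Lambda_w)$ consists of the points whose forward iterates stay close to the leaves $\Lambda_{\tau^jw}$. It is fibred over $\Lambda_w$ by exponentially contracted discs, the stable fibers, and this fibration is at least $C^{10}$. The same holds on the unstable side. The splitting in A2 is $C^8$, by the $C^r$ section theorem.

All these objects persist under small perturbations, symplectic or not, and depend continuously on the map. For a smooth family $F_t$ they have the stated regularity jointly in $t$, and depend continuously on the family. This follows by applying the theory to $(t,z)\mapsto(t,F_tz)$.

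\subsection{Holonomies}\label{sub:hol}
Let $v$ be tangent to a stable fiber, and let $v'$ be tangent to $W^s_\loc(\Lambda_w)$ at the same point. Then
\[
\Omega(v,v')=\lim_{j\to\infty}\Omega(DF^jv,DF^jv')=0.
\]
The unstable side is symmetric. So $E^s$ and $E^u$ are isotropic and $\Omega$-orthogonal to the leaves. It follows that the leaves are symplectic and that $\Omega$ puts $E^s$ and $E^u$ in duality. It also follows that the stable and unstable manifolds are coisotropic, and that their fibers are their characteristic leaves.

If $w$ and $w'$ are forward asymptotic, sliding along stable fibers defines a diffeomorphism $h^s_{w,w'}:\Lambda_w\to\Lambda_{w'}$. It is symplectic, because the fibers are characteristic. It depends continuously on pairs $(w,w')$ that agree in all coordinates $\ge0$. Unstable holonomies $h^u_{w,w'}$ are defined in the same way. The scattering map of a channel $\Lambda_w$ is $h^s_{w,o}\circ h^u_{o,w}$.

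Suppose that $w^+$ agrees with $o$ in the coordinates $\geq 0$, and $w^-$ agrees with $o$ in the coordinates $\le0$. Let $w^*$ have the past of $w^+$ and the future of $w^-$. The \emph{loop map} of $(w^+,w^-)$ is the symplectic diffeomorphism
\begin{equation}\label{eq:loop}
G=h^u_{w^-,o}\circ h^s_{w^*,w^-}\circ h^u_{w^+,w^*}\circ h^s_{o,w^+}:\Lambda\to\Lambda.
\end{equation}

\subsection{Coordinates near $\Lambda$}
Identify a neighborhood of $\Lambda$ with a neighborhood of the zero section of $E^s\oplus E^u$, by a $C^{10}$ diffeomorphism tangent to the identity along $\Lambda$. We choose it so that, in the coordinates $(x,s,u)$,
\[
W^s_\loc(\Lambda)=\{u=0\},\qquad W^u_\loc(\Lambda)=\{s=0\},
\]
and the fibers of these two manifolds are given by $x=\mathrm{const}$.

We make the three bundles orthogonal, and give $E^u$ the norm dual to that of $E^s$. Then $DF^{-1}:E^u_{f(x)}\to E^u_x$ obeys the bounds of A2, with the same $\lambda(x)$. Put
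\[
\lambda_j(x)=\lambda(x)\lambda(fx)\cdots\lambda(f^{j-1}x)\le\mu^{-20j}.
\]
Since $s\circ F$ vanishes on $\{s=0\}$, we can write near $\Lambda$
\begin{equation}\label{eq:hadamard}
s(Fz)=A(z)\,s(z),\qquad \|A(z)\|<\lambda(x(z)),
\end{equation}
with $A$ of class $C^9$.

We will use the following \emph{product estimate} several times. Let $k\le4$. Take an orbit segment $z_0,\dots,z_l$ of a sequence of maps whose $C^k$ norms are uniformly bounded, and whose first derivatives have norm at most some $\mu_1\in(1,\mu)$. Take a composition of $O(l)$ linear maps, each a uniformly $C^k$ function of one of the points $z_j$. Suppose their norms are bounded by numbers $\ell_i\ge c$. Then the derivatives of order at most $k$ of the composition, with respect to $z_0$, are bounded by
\begin{equation}\label{eq:product}
C\mu^{kl}\prod_i\ell_i.
\end{equation}
Indeed, the $k$-th derivatives of $z_j$ are $O(\mu_1^{kj})$. The Leibniz rule produces $O(l^k)$ terms, and this factor is absorbed by $(\mu/\mu_1)^{kl}$.

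\subsection{The positions of the channels}

\begin{lem}\label{lem:sigma}
The limit \eqref{eq:sigma} exists in $C^4$ on $W^s_\loc(\Lambda)$. It satisfies
\[
\sigma^s\circ F=DF\circ\sigma^s,\qquad \sigma^s(x,s)=s_1+O(|s|^2),
\]
and it is a submersion on each stable fiber. The same holds for $\sigma^u$.

For a smooth family of maps near $F$, symplectic or not, the sections $a_w$ and $b_w$ are $C^4$ jointly in the point and the parameter. They depend continuously on the family.
\end{lem}

\begin{proof}
On $\{u=0\}$ we have
\begin{equation}\label{eq:quadratic}
F(x,s)=(fx,\;DF\,s+Q(x,s)),
\end{equation}
where $Q=Q_1+Q_2$ vanishes to second order at $s=0$. The $j$-th increment of the sequence \eqref{eq:sigma} is $DF^{-j-1}Q_1(F^jz)$. By A2, \eqref{eq:hadamard} and \eqref{eq:product}, its derivatives of order at most $4$ are bounded by
\[
C\mu^{4j}\cdot\mu^{j}\lambda_j(x)^{-1}\cdot\lambda_j(x)^2\le C\mu^{-15j}.
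\]
This proves convergence. A change of coordinates alters $s_1$ by $O(|s|^2)$, so the same bound shows that the limit is intrinsic. Each increment vanishes to second order at $s=0$, which gives the expansion. The submersion property holds near $\Lambda$, and extends to the global fibers by equivariance.

These estimates are uniform for nearby maps, and remain valid when a parameter is added to the center variables. Together with Subsection \ref{sub:nh}, this gives the last assertion.
\end{proof}

In that assertion, the manifold $\Lambda$ and the bundles of a nearby map are identified with those of $F$ by projection. By equivariance,
\begin{equation}\label{eq:equivariance}
a_{\tau w}\circ f=DF\,a_w,\qquad b_{\tau w}\circ f=DF\,b_w.
\end{equation}
So each of the conditions (i) and (ii) in A3 is preserved when all the $w_i$ are shifted by the same power of $\tau$.

\section{Elementary building blocks: small loops}\label{sec:blocks}

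We work in one of finitely many Darboux charts of $\Lambda$, over which the bundles are trivialized. Estimates are uniform on compact subsets of the chart. If $w^\pm$ are close to $o$, then
\[
W^u_\loc(\Lambda_{w^+})=\{s=\alpha(x,u)\},\qquad
W^s_\loc(\Lambda_{w^-})=\{u=\beta(x,s)\}
\]
for some functions $\alpha$ and $\beta$. We abbreviate $\alpha(x)=\alpha(x,0)$ and $\beta(x)=\beta(x,0)$.

\subsection{The effect of one loop}

\begin{lem}\label{lem:area}
Let $\delta>0$ be small. Suppose that $\alpha$ and $\beta$ have $C^2$ norm $O(\delta)$ on the ball of radius $\delta^{1/2}$ about $(x_0,0)$. Put $h(x)=\Omega_x(\alpha(x),\beta(x))$. Then, on the ball $B(x_0,3\delta)$, the loop map satisfies $\|G-\id\|_{C^1}=O(\delta^2)$ and
\begin{equation}\label{eq:area}
\Omega_x(G(x)-x,\xi)=dh_x(\xi)+O(\delta^3)
\end{equation}
for all unit vectors $\xi\in T_x\Lambda$.
\end{lem}

\begin{proof}
We first locate the four sides of the loop. The characteristic distribution of a coisotropic graph is a smooth function of the point and of the tangent space. On $\{s=0\}$ it is $dx=0$. Hence on $\{s=\alpha\}$ it has the form
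\[
dx=\Theta(x,u)\,du,\qquad \|\Theta\|_{C^1}=O(\delta).
\]
The unstable fiber through $(x,\alpha(x),0)$ is therefore $u\mapsto(X,\alpha(X,u),u)$, where $X=X(x,u)$ satisfies
\[
|X-x|+\|\partial_xX-I\|=O(\delta|u|),\qquad \|\partial_uX\|=O(\delta).
\]
It meets $\{u=\beta\}$ at the unique solution of $u=\beta(X,\alpha(X,u))$. This solution is $\beta(x)+O(\delta^2)$, in $C^1$ as a function of $x$. The stable fibers of $\{u=\beta\}$ obey the analogous estimates.

Parametrize the stable sides linearly in $s$, and the unstable sides linearly in $u$. Close the loop by the straight segment from $G(x)$ to $x$. This gives a family of closed pentagons $\gamma(x,t)$. Let $\gamma^0(x,t)$ be the boundary of the parallelogram with successive vertices
\[
(x,0,0),\quad(x,\alpha(x),0),\quad(x,\alpha(x),\beta(x)),\quad(x,0,\beta(x)),
\]
with a constant fifth side. By the estimates above, $e=\gamma-\gamma^0$ is $O(\delta^2)$ in $C^1$ with respect to $(x,t)$, on each side. In particular $\|G-\id\|_{C^1}=O(\delta^2)$.

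Now consider
\[
\mathcal I(\gamma)=\oint\Omega(\partial_\xi\gamma,\partial_t\gamma)\,dt,
\]
the derivative in the direction $\xi$ of the symplectic area enclosed by $\gamma(x,\cdot)$. As $x$ varies, each of the first four sides moves inside a fixed coisotropic manifold, and is tangent to its characteristic distribution. These sides contribute nothing. The fifth side gives
\[
\mathcal I(\gamma)=\Omega_x(G(x)-x,\xi)+O(\delta^4).
\]

The area enclosed by $\gamma^0(x,\cdot)$ is
\[
\int_0^1\!\!\int_0^1\Omega_{(x,\,t\alpha(x),\,t'\beta(x))}(\alpha(x),\beta(x))\,dt\,dt',
\]
which equals $h(x)+O(\delta^3)$ in $C^1$. So $\mathcal I(\gamma^0)=dh_x(\xi)+O(\delta^3)$.

Finally, $\partial_t\gamma^0=O(\delta)$, $\partial_\xi\gamma^0=\xi+O(\delta)$ and $\gamma^0=(x,0,0)+O(\delta)$. Therefore
\[
\mathcal I(\gamma)-\mathcal I(\gamma^0)=\oint\Omega_{(x,0,0)}(\xi,\partial_te)\,dt+O(\delta^3).
\]
The integral vanishes, because $e(x,\cdot)$ is a closed curve.
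\end{proof}

\subsection{Loops of a prescribed size}
Let $w_1,\dots,w_n$ be the sequences in A3. Fix a large $L$, and put $w_i^\pm=\tau^{\pm L}w_i$. Then all forward shifts of $w_i^+$, and all backward shifts of $w^-_i$, are close to $o$.

Given $x\in\Lambda$ and a small $\delta>0$, put $\eta=\delta^{10/9}$. Let $l$ and $l'$ be the least integers such that
\[
\lambda_l(f^{-l}x)\le\eta,\qquad \lambda_{l'}(x)\le\eta.
\]
Both products are at least $c\eta$. Hence
\begin{equation}\label{eq:mul}
\mu^{l},\ \mu^{l'}\le C\eta^{-1/20}.
\end{equation}
Also $l,l'\to\infty$ as $\delta\to0$, uniformly in $x$. We use the loops defined by
\begin{equation}\label{eq:choice}
w^+=\tau^lw_i^+,\qquad w^-=\tau^{-l'}w_j^-,\qquad 1\le i,j\le n.
\end{equation}
Write $\alpha=\alpha_1+\alpha_2$ and $\beta=\beta_1+\beta_2$ according to the splittings. Let $j^1_x$ denote the $1$-jet at $x$ of a section over $\Lambda$.

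\begin{lem}\label{lem:sides}
For the choice \eqref{eq:choice}, the hypothesis of Lemma \ref{lem:area} holds with $x_0=x$. Moreover,
\begin{align*}
|j^1_x(\alpha_1-a_{w^+})|&\le C\delta^2, & |j^1_x\alpha_2|&\le C\eta\mu^{-8l},\\
|j^1_x(\beta_1-b_{w^-})|&\le C\delta^2, & |j^1_x\beta_2|&\le C\eta\mu^{-8l'}.
\end{align*}
\end{lem}

\begin{proof}
By symmetry it suffices to treat $\alpha$. Let $D_k=W^u_\loc(\Lambda_{\tau^kw_i^+})$. These graphs are uniformly $C^2$, and $C^1$-close to $\{s=0\}$. The map $F^{-1}$ sends $D_k$ into $D_{k-1}$, with derivative of norm at most some $\mu_1<\mu$. For $z\in D_l$, equation \eqref{eq:hadamard} gives
\[
s(z)=A(F^{-1}z)\cdots A(F^{-l}z)\,s(F^{-l}z).
\]

Suppose that $z$ is within $C\delta^{1/2}$ of $\bar z=(x,\alpha(x),0)$. The $x$-coordinate of $F^{-k}\bar z$ is $f^{-k}x$. The distances from $F^{-k}z$ to $F^{-k}\bar z$, for $k\le l$, add up to at most $C\mu^l\delta^{1/2}$, which is bounded by \eqref{eq:mul}. Since $\log\lambda$ is Lipschitz, the product of the norms of the factors is at most $C\lambda_l(f^{-l}x)\le C\eta$. By \eqref{eq:product}, the derivatives of $\alpha$ of order at most $2$ are bounded by
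\[
C\mu^{2l}\eta\le C\eta^{9/10}=C\delta.
\]

The estimate for $\alpha_1$ follows, because $a_{w^+}(x)=\sigma^s(x,\alpha(x))$ and $\sigma^s=s_1+O(|s|^2)$.

For $\alpha_2$, put $y=f^{-l}x$, and let $z$ be the point of $\Lambda_{w_i^+}$ on the stable fiber of $y$. By \eqref{eq:quadratic},
\[
\alpha_2(x)=DF^l\,s_2(z)+\sum_{k<l}DF^{l-1-k}\,Q_2(F^kz).
\]
The first term is at most $C\eta\mu^{-10l}$. The $k$-th term of the sum is at most
\[
C\mu^{-10(l-k)}\frac{\lambda_l(y)}{\lambda_k(y)}\,\lambda_k(y)^2\le C\eta\mu^{-10l}\mu^{-10k}.
\]
By \eqref{eq:product}, differentiating with respect to $y$ costs a factor $C\mu^l$. Passing from $y$ to $x$ costs another factor $\mu^l$.
\end{proof}

\subsection{Loops acting in every direction}

\begin{prop}\label{prop:block}
Assume A3. For every sufficiently small $\delta>0$, every $x\in\Lambda$ and every unit vector $\xi\in T_x\Lambda$, there is a loop map $G$ such that
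\[
\|G-\id\|_{C^1(B(x,3\delta))}\le C\delta^2,\qquad
|\Omega_x(G(x)-x,\xi)|\ge\delta^{5/2}.
\]
\end{prop}

\begin{proof}
We use the loops \eqref{eq:choice}. The first inequality follows from Lemmas \ref{lem:area} and \ref{lem:sides}. By A3(ii) and compactness, we can fix $j$ such that $|b_{w_j^-}(f^{l'}x)|\ge c$. It remains to choose $i$.

Put $h_i=\Omega(a_{w^+},b_{w^-})$, a function on $\Lambda$. The splittings of $E^s$ and $E^u$ are dual, so $h=\Omega(\alpha_1,\beta_1)+\Omega(\alpha_2,\beta_2)$. The two lemmas therefore give
\begin{equation}\label{eq:errors}
\big|\Omega_x(G(x)-x,\xi)-dh_i(\xi)\big|\le C\delta^3+C\eta^2\mu^{-8(l+l')}.
\end{equation}

We estimate $dh_i$ by pulling it back to $y=f^{-l}x$. By \eqref{eq:equivariance} and the invariance of $\Omega$,
\[
h_i\circ f^l=\Omega(a_{w_i^+},b),\qquad b=b_{\tau^{-l-l'}w_j^-}.
\]
The section $b$ does not depend on $i$. By A2,
\[
|b(y)|=|DF^{-l-l'}b_{w_j^-}(f^{l'}x)|\ge c\,\eta^2\mu^{-l-l'}.
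\]
Let $\xi'=Df^{-l}\xi$, so that $|\xi'|\ge\mu^{-l}$. With the dual connection on $E^u_1$,
\[
dh_i(\xi)=\Omega(\nabla_{\xi'}a_{w_i^+},b(y))+\Omega(a_{w_i^+}(y),\nabla_{\xi'}b).
\]
We have no information on $\nabla_{\xi'}b$, and we need none. After division by $|\xi'|$, the right side is one linear functional, of norm at least $c|b(y)|$, evaluated on the $n$ vectors of A3(i) for the direction $\xi'/|\xi'|$. By compactness these vectors span uniformly. Hence, for some $i$,
\[
|dh_i(\xi)|\ge c\,|\xi'|\,|b(y)|\ge c\,\eta^2\mu^{-2l-l'}.
\]

For small $\delta$ this is much larger than the last term of \eqref{eq:errors}. By \eqref{eq:mul} it is also at least $c\eta^{43/20}=c\delta^{43/18}$. Since $43/18<5/2<3$, the proposition follows.
\end{proof}

\section{Existence of diffusing orbits}\label{sec:orbits}

\subsection{Absence of barriers}

\begin{prop}\label{prop:ergodic}
Assume A3. If a measurable set $Y\subset\Lambda$ is invariant, up to null sets, under every loop map, then $m_o(Y)$ is $0$ or $1$.
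\end{prop}

\begin{proof}
Work in a Darboux chart, where the loop maps preserve Lebesgue measure. Let $\varphi=1_Y$. Let $\psi_\delta$ be a standard mollifier supported in the ball of radius $\delta$, and put $\varphi_\delta=\varphi*\psi_\delta$. We claim that, on compact subsets of the chart,
\begin{equation}\label{eq:gradient}
|d\varphi_\delta|\le C\delta^{-1/2}.
\end{equation}

Fix $x$. Choose a unit vector $\xi$ such that $|d\varphi_\delta(x)|\,\Omega_x(\cdot,\xi)$ is $d\varphi_\delta(x)$, with Euclidean norms in the chart. Let $G$ be given by Proposition \ref{prop:block}, and put $v=G(x)-x$. Then $|v|\le C\delta^2$, and
\[
|G(y)-y-v|\le C\delta^3\qquad\text{for }y\in B(x,3\delta).
\]
Change variables by $G$, and use $\varphi\circ G=\varphi$ and $|d\psi_\delta|\le C\delta^{-2d-1}$. We obtain
\[
\varphi_\delta(x+v)=\int\varphi(y)\,\psi_\delta(x+v-G(y))\,dy=\varphi_\delta(x)+O(\delta^2).
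\]
The second derivatives of $\varphi_\delta$ are $O(\delta^{-2})$. So Taylor's formula gives
\[
\delta^{5/2}\,|d\varphi_\delta(x)|\le|d\varphi_\delta(x)v|\le C\delta^2+C\delta^{-2}|v|^2\le C\delta^2.
\]
This proves \eqref{eq:gradient}.

By \eqref{eq:gradient}, the function $\varphi_\delta*\psi_{\delta/2}=\varphi_{\delta/2}*\psi_\delta$ is within $C\delta^{1/2}$ of both $\varphi_\delta$ and $\varphi_{\delta/2}$. Hence $\varphi_{2^{-k}}$ converges locally uniformly, and $\varphi$ agrees almost everywhere with a continuous function. That function takes only the values $0$ and $1$, and $\Lambda$ is connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mixing}}
We use the following theorem of Coud\`ene \cite{Coudene}. Let $T$ be an invertible Borel map of a metric space that preserves a probability measure, and let $\varphi_0\in L^2$. Then every weak limit $\varphi$ of a subsequence of $\varphi_0\circ T^j$ is constant on stable sets and on unstable sets, after removing a null set. To prove mixing, it therefore suffices to show that every such $\varphi\in L^2(m_\nu)$ is constant.

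Let $\varphi_w$ be the restriction of $\varphi$ to $\Lambda_w$. The holonomies preserve volume. So there is a set $\Sigma_0$ of full $\nu$-measure such that, for $w,w'\in\Sigma_0$,
\[
\varphi_{w'}\circ h^{s}_{w,w'}=\varphi_w\quad\text{or}\quad\varphi_{w'}\circ h^{u}_{w,w'}=\varphi_w
\qquad m_w\text{-almost everywhere,}
\]
whenever $w$ and $w'$ are forward or backward asymptotic, respectively.

We now pass from almost every leaf to the particular leaf $\Lambda$, as in \cite{AV}. Let $\Sigma_1$ be the cylinder of sequences with the same zeroth symbol as $o$. For $w,w'\in\Sigma_1$, let $[w,w']$ have the past of $w$ and the future of $w'$. On $\Sigma_1$ the measure $\nu$ is a product of measures on pasts and on futures. So we can fix $\bar w\in\Sigma_0\cap\Sigma_1$ such that $[\bar w,w]$ and $[w,\bar w]$ belong to $\Sigma_0$ for almost every $w\in\Sigma_1$. For all $w\in\Sigma_1$, define
\[
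\varphi'_w=\varphi_{\bar w}\circ h^u_{[\bar w,w],\bar w}\circ h^s_{w,[\bar w,w]},\qquad
\varphi''_w=\varphi_{\bar w}\circ h^s_{[w,\bar w],\bar w}\circ h^u_{w,[w,\bar w]}.
\]

The holonomies are continuous in $w$ and preserve volume, so both families are continuous in $w$ in the $L^2$ sense. Both agree with $\varphi_w$ for almost every $w$. Since $\nu$ has full support, they agree with each other for every $w\in\Sigma_1$.

By construction, $\varphi'$ is invariant under stable holonomies between sequences with the same future. Likewise $\varphi''$ is invariant under unstable holonomies between sequences with the same past. It follows from \eqref{eq:loop} that $\varphi'_o$ is invariant under all loop maps. Proposition \ref{prop:ergodic}, applied to its sublevel sets, shows that $\varphi'_o$ is constant. Thus $\varphi$ is constant over $\Sigma_1$.

Finally, the shift is mixing, and admissible changes of finitely many symbols preserve $\nu$-null sets. So almost every $w\in\Sigma$ is asymptotic to an element of $\Sigma_0\cap\Sigma_1$ over which $\varphi$ takes this constant value. Hence $\varphi$ is constant, and $m_\nu$ is mixing. The other assertions follow from Birkhoff's ergodic theorem, because $m_\nu$ has support $\K$. \qed

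\section{Generic perturbations}\label{sec:generic}

\subsection{A transversality lemma}
Let $m=\dim E^s_1$ and $n=2m+4d$. Fix sequences $w_1,\dots,w_n$ homoclinic to $o$, lying on distinct orbits of $\tau$. Consider a smooth family of maps $F_{t,e}$ satisfying A1 and A2, where $t$ lies in a ball of $\mathbb R^k$ and $e$ in an interval. Put
\[
J(t,e,x)=\big(j^1_xa_{w_i},\;b_{w_i}(x)\big)_{1\le i\le n}.
\]

\begin{lem}\label{lem:transversality}
If $\partial_tJ$ is everywhere surjective, then for almost every $t$ the map $F_{t,e}$ satisfies A3 for all $e$.
\end{lem}

\begin{proof}
For unit $\xi\in T_x\Lambda$, consider the map
\[
(t,e,x,\xi)\longmapsto(a_{w_i}(x),\nabla_\xi a_{w_i})_{1\le i\le n}.
\]
It is $C^1$, and it is a submersion in $t$. The $n$-tuples that do not span $\mathbb R^{2m}$ form a finite union of manifolds of codimension at least $n-2m+1=4d+1$. The variables $(e,x,\xi)$ range over a manifold of dimension $4d$. So the preimage of the non-spanning tuples is a finite union of manifolds of dimension less than $k$. Its projection to the $t$-space is null. This proves (i).

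The simultaneous vanishing of the $b_{w_i}(x)$ has codimension $nm>2d+1$, so (ii) follows in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}\label{sub:move}
Openness follows from Subsection \ref{sub:nh}, Lemma \ref{lem:sigma} and compactness.

For density, we show that the channels $\Gamma_i=\Lambda_{w_i}$ can be moved independently. Let $W^s_i=W^s_\loc(\Gamma_i)$ and $W^u_i=W^u_\loc(\Gamma_i)$. These are open pieces of $W^s(\Lambda)$ and $W^u(\Lambda)$, which we may take as thin as we like. Choose small disjoint neighborhoods of the $\Gamma_i$ that avoid a neighborhood of $\Lambda$ and all the sets $F^k(W^s_j)$, $F^{-k}(W^u_j)$ with $k\ge1$. Let $H$ be supported in their union, and put $F_t=\Phi_{tH}\circ F$.

The manifold $\Lambda$, its bundles, the pieces $W^s_i$ and the map $\sigma^s$ on them are the same for $F_t$ as for $F$. The piece $W^u_i$ is replaced by $\Phi_{tH}(W^u_i)$, on which the new map $\sigma^u$ is $\sigma^u\circ\Phi_{tH}^{-1}$. The new channel is $\Phi_{tH}(W^u_i)\cap W^s_i$.

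Along $\Gamma_i$, let $X^s$ and $X^u$ be the components of the Hamiltonian vector field of $H$ in the splitting $E^s\oplus T\Gamma_i\oplus E^u$. Differentiating at $t=0$, we find
\begin{equation}\label{eq:variation}
\partial_ta_{w_i}=D\sigma^s(X^s),\qquad \partial_tb_{w_i}=-D\sigma^u(X^u).
\end{equation}
Here the right sides are evaluated at the points of $\Gamma_i$ on the stable, respectively unstable, fiber of $x$.

The bundle $E^s\oplus E^u$ is the symplectic orthogonal of $T\Gamma_i$. So $X^s$ and $X^u$ can be prescribed freely, by choosing the normal derivative of a function $H$ that vanishes on $\Gamma_i$. By Lemma \ref{lem:sigma}, $D\sigma^s$ and $D\sigma^u$ are surjective along the fibers. Approximating $H$ in $C^2$ by smooth functions, we see that the variations \eqref{eq:variation} are $C^1$-dense among all $n$-tuples of pairs of sections.

By compactness of $\Lambda$, there are smooth $H_1,\dots,H_k$ such that, for the family $\Phi_{\sum t_jH_j}\circ F$, the derivative $\partial_tJ$ is surjective at $t=0$ for every $x$. By Lemma \ref{lem:sigma}, this remains true when the $H_j$ are replaced by sufficiently close elements of $\mathcal H$, and it then holds for all small $t$. Let $\mathcal W$ be the span of these elements, and apply Lemma \ref{lem:transversality}. \qed

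\subsection{Proof of Theorem \ref{thm:geodesic}}
We absorb $K$ into $V$.

\subsubsection{Reduction to a map}
At energy $E=1/(2\eps^2)$, multiply the momentum by $\eps$ and divide the time by $\eps$. Then $(q,p)$ follows the Hamiltonian $\frac12|p|^2+\kappa V(q,z)$, with $\kappa=\eps^2$, while $z$ follows the Hamiltonian $\eps V(q,\cdot)$.

We treat $\kappa$ and $\eps$ as independent small parameters. The function $\frac12|p|^2+\kappa V$ is still conserved. We identify its level $1/2$ with $S^*M\times N$ by radial projection.

Choose a small disc $S\subset S^*M$ transverse to the hyperbolic orbit, whose return map $F_0$ has a horseshoe containing the fixed point. The return map $F_{\kappa,\eps,V}$ to $S\times N$ depends smoothly on $(\kappa,\eps)$, and equals $F_0\times\id$ at $(0,0)$. By Subsection \ref{sub:product}, it satisfies the rate conditions of A1 and A2 for small $(\kappa,\eps)$. For $\kappa=\eps^2>0$ it is the return map of a Hamiltonian flow, hence symplectic.

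Identify $\Lambda$ with $N$ by projection. In the same way, identify the fibers of $E^s_1$ and $E^u_1$ with the corresponding generalized eigenspaces $e^s$ and $e^u$ of $F_0$.

\subsubsection{Moving the channels with a potential}
Choose $w_1,\dots,w_n$ so that their homoclinic geodesics $\gamma_1,\dots,\gamma_n$ have distinct images. Their tails converge to the closed geodesic, and on compact parameter intervals they have only finitely many crossings. So each $\gamma_i$ passes exactly once through some small ball $B_i\subset M$ that avoids the other $\gamma_j$, the closed geodesic and the projection of $S$.

For $U\in C^\infty(M)$, consider the system $\frac12|p|^2+\kappa U(q)$ on $T^*M$. Let $\mathcal M(U)\in(e^s\oplus e^u)^n$ be the derivative at $\kappa=0$ of the positions of its $n$ homoclinic orbits. We claim that the linear map $\mathcal M$ is surjective.

Take $U$ supported in $B_i$ and vanishing along $\gamma_i$. Its gradient along $\gamma_i$ can be any normal field supported in a short arc. To first order, the orbit is displaced by the solution of the inhomogeneous Jacobi equation
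\[
Y''+R(Y,\dot\gamma_i)\dot\gamma_i=-\nabla U
\]
that vanishes before the arc. Any terminal value $(Y,Y')$ can be obtained: choose $Y$, and define $\nabla U$ by the equation. The return map is unchanged near the fixed point, near the other homoclinic orbits, and near all points of the $i$-th orbit except one. The computation \eqref{eq:variation} now shows that the two positions of $\gamma_i$ can be varied freely, while the others stay fixed. This proves the claim.

Consider a family $V_t=V+\sum_kt_kU_k(q)\chi_k(z)$. When $\kappa=0$, the return map is a skew product over $F_0$. The positions are then those of $F_0$, so $\partial_tJ=0$. When $\eps=0$, the variable $z$ is frozen. So, at $\kappa=\eps=0$,
\[
\partial_\kappa\partial_{t_k}(a_{w_i},b_{w_i})_{1\le i\le n}=\chi_k(z)\,\mathcal M(U_k).
\]
Choose finitely many pairs $(U_k,\chi_k)$ such that $\partial_\kappa\partial_tJ$ is surjective at $\kappa=\eps=0$, for every $z\in N$.

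By Lemma \ref{lem:sigma}, $\kappa^{-1}\partial_tJ$ extends continuously to $\kappa=0$, and depends continuously on $V$. Hence each potential has a neighborhood $\mathcal U$, and there is $\eps_0>0$, such that $\partial_tJ$ is surjective for all $V\in\mathcal U$, all $0<\eps\le\eps_0$ and $\kappa=\eps^2$.

Apply Lemma \ref{lem:transversality} with $e=\eps$. For each $\eps_1>0$, the potentials for which A3 holds for all $\eps\in[\eps_1,\eps_0]$ are dense in $\mathcal U$. They also form an open set. So, for a residual set of $V\in\mathcal U$, condition A3 holds for all $\eps\in(0,\eps_0]$. Countably many such neighborhoods cover $C^\infty(M\times N)$. Since $\Lambda$ projects onto $N$, Theorem \ref{thm:mixing} gives (a).

\subsubsection{The Anosov case}
For small $\eps$, the time-one map of the rescaled flow is close to the product of the geodesic time-one map with the identity. It is therefore partially hyperbolic and center bunched, and it preserves a smooth volume.

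Let $Z$ be a sublevel set of the Birkhoff average, along the flow, of a continuous function. By Hopf's argument, $Z$ agrees up to null sets with a union of strong stable leaves, and with a union of strong unstable leaves. Burns and Wilkinson \cite[Theorem 5.1]{BW} proved that, for a $C^2$ center bunched partially hyperbolic diffeomorphism, the set $\widehat Z$ of Lebesgue density points of such a set is exactly saturated by both foliations. The set $\widehat Z$ is also Borel and invariant under the flow.

The fibers of the return map are the projections, along the flow, of the strong leaves. So $\widehat Z\cap\Lambda$ is invariant under all loop maps. By Proposition \ref{prop:ergodic}, after replacing $\widehat Z$ by its complement if necessary, $\widehat Z\cap\Lambda$ is null in $\Lambda$. Let $W$ be the stable manifold of the flow-out of $\Lambda$. By saturation, $\widehat Z\cap W$ is null in $W$.

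The geodesic flow is a transitive Anosov flow. So a compact piece of the stable manifold of the closed orbit crosses, transversally, every strong unstable disc of some fixed radius. This property passes to the product with $N$ and persists for small $\eps$. Thus every strong unstable leaf meets $W$ transversally. By absolute continuity of the strong unstable foliation, $\widehat Z$ is null.

All Birkhoff averages of continuous functions are therefore constant almost everywhere, which proves (b). \qed

\subsection{Scope of the method}
We have not tried to optimize the exponents in A1 and A2. The proof uses that the leaves are closed manifolds, so that the channels cover all of $\Lambda$. It does not treat channels defined over only part of $\Lambda$, such as those at a simple resonance of an a priori stable system. It also gives no estimate of the diffusion time.

\begin{thebibliography}{99}

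\bibitem{Arnold} V.~I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964), 581--585.

\bibitem{AV} A.~Avila and M.~Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. \textbf{181} (2010), 115--189.

\bibitem{Berger} P.~Berger, \emph{Persistence of laminations}, Bull. Braz. Math. Soc. \textbf{41} (2010), 259--319.

\bibitem{BKZ} P.~Bernard, V.~Kaloshin and K.~Zhang, \emph{Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. \textbf{217} (2016), 1--79.

\bibitem{BT} S.~Bolotin and D.~Treschev, \emph{Unbounded growth of energy in nonautonomous Hamiltonian systems}, Nonlinearity \textbf{12} (1999), 365--388.

\bibitem{BG} N.~Br\"annstr\"om and V.~Gelfreich, \emph{Drift of slow variables in slow-fast Hamiltonian systems}, Phys. D \textbf{237} (2008), 2913--2921.

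\bibitem{Brin} M.~I. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. \textbf{9} (1975), 8--16.

\bibitem{BW} K.~Burns and A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. \textbf{171} (2010), 451--489.

\bibitem{CY} C.-Q. Cheng and J.~Yan, \emph{Arnold diffusion in Hamiltonian systems: a priori unstable case}, J. Differential Geom. \textbf{82} (2009), 229--277.

\bibitem{Coudene} Y.~Coud\`ene, \emph{On invariant distributions and mixing}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 109--112.

\bibitem{DLS00} A.~Delshams, R.~de la Llave and T.~M. Seara, \emph{A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\mathbb T^2$}, Comm. Math. Phys. \textbf{209} (2000), 353--392.

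\bibitem{DLS08} A.~Delshams, R.~de la Llave and T.~M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. \textbf{217} (2008), 1096--1153.

\bibitem{FMT} M.~Field, I.~Melbourne and A.~T\"or\"ok, \emph{Stability of mixing and rapid mixing for hyperbolic flows}, Ann. of Math. \textbf{166} (2007), 269--291.

\bibitem{GT} V.~Gelfreich and D.~Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. \textbf{353} (2017), 507--547.

\bibitem{GL} M.~Gidea and R.~de la Llave, \emph{Perturbations of geodesic flows by recurrent dynamics}, J. Eur. Math. Soc. \textbf{19} (2017), 905--956; arXiv:1307.1617.

\bibitem{GLS} M.~Gidea, R.~de la Llave and T.~M. Seara, \emph{A general mechanism of diffusion in Hamiltonian systems: qualitative results}, Comm. Pure Appl. Math. \textbf{73} (2020), 150--209.

\bibitem{GKMR} M.~Guardia, V.~Kaloshin, P.~Mart\'in and P.~Roldan, \emph{Stochastic behavior along mean motion resonances in the restricted planar 3-body problem}, arXiv:2603.19894.

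\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KN} A.~Koropecki and M.~Nassiri, \emph{Transitivity of generic semigroups of area-preserving surface diffeomorphisms}, Math. Z. \textbf{266} (2010), 707--718.

\bibitem{LeCalvez} P.~Le Calvez, \emph{Drift orbits for families of twist maps of the annulus}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 869--879.

\bibitem{LZ} M.~Leguil and Z.~Zhang, \emph{$C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems}, J. Eur. Math. Soc. \textbf{24} (2022), 3379--3438.

\bibitem{Liverani} C.~Liverani, \emph{On contact Anosov flows}, Ann. of Math. \textbf{159} (2004), 1275--1312.

\bibitem{Moeckel} R.~Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. \textbf{292} (2002), 163--171.

\bibitem{NP} M.~Nassiri and E.~Pujals, \emph{Robust transitivity in Hamiltonian dynamics}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 191--239.

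\bibitem{Shilnikov} L.~P. Shilnikov, \emph{On the question of the structure of the neighborhood of a homoclinic tube of an invariant torus}, Soviet Math. Dokl. \textbf{9} (1968), 624--628.

\bibitem{Treschev} D.~Treschev, \emph{Arnold diffusion far from strong resonances in multidimensional a priori unstable Hamiltonian systems}, Nonlinearity \textbf{25} (2012), 2717--2757.

\end{thebibliography}

\end{document}
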